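# Submodular function minimization with a truly subquadratic number of queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an integer-valued submodular function on $n$ elements with values in $[-M,M]$ can be minimized exactly with $n^{2-c}\log^{O(1)}(nM)$ evaluation queries, for an absolute constant $c>0$. All previous algorithms used a number of queries that was at least quadratic in $n$ or polynomial in $M$.

## 1. Introduction

Let $f:2^V\to\mathbb Z$ be submodular, with $|V|=n$ and $|f|\le M$. How many evaluations are needed to minimize $f$? The best previous bounds are as follows.

- Lee, Sidford and Wong [LSW] use $O(n^2\log nM)$ queries. Jiang [J] uses $O(n^2\log n)$ queries and exponential time. Ene and Nguyen [EN] recently achieved $O(n^2\log n)$ queries in strongly polynomial time.
- Chakrabarty, Lee, Sidford and Wong [CLSW] use $\tilde O(nM^3)$ queries. Axelrod, Liu and Sidford [ALS] improved this to $\tilde O(nM^2)$, which is subquadratic only when $M\ll\sqrt n$.
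- The best lower bound is $\Omega(n\log n)$, for deterministic algorithms [CGJS].

The paper [CLSW] gave two reasons to regard $n^2$ as a barrier. Algorithms that use only full subgradients need $\Omega(n)$ of them, at $n$ queries each. Also, the shortest known certificate of optimality had $\Theta(n^2)$ values. We break this barrier.

**Theorem 1.** Let $c=1/30000$ and $M\geq1$. There is a randomized algorithm that, given an evaluation oracle for a submodular $f:2^V\to[-M,M]$, always returns a set $S$ with $f(S)<\min f+1$. Its expected number of queries is
$$n^{2-c}\log^{O(1)}(nM).$$
In particular, it minimizes integer-valued functions exactly.

The theorem has three immediate consequences.

1. For some $c'>0$, $O(n^{2-c'})$ queries suffice for all integer-valued functions with $M\le 2^{n^{c'}}$.
2. A function with values in $[-1,1]$ can be minimized to additive error $\varepsilon$ with $n^{2-c}\log^{O(1)}(n/\varepsilon)$ queries.
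3. A minimum $s$–$t$ cut in a directed or undirected graph with nonnegative integer weights up to $2^{n^{c'}}$ can be found with $O(n^{2-c'})$ cut queries. The weighted problem is listed as open in [CL]. Subquadratic bounds for directed reachability appeared only in 2026; see [FMS] and its references.

Section 8 shows separately that every real-valued submodular function has an optimality certificate with $O(n\log n)$ values.

Theorem 1 concerns query complexity. The algorithm computes with explicitly known distributions, and we do not bound the time this takes. The constant $c$ is small and has not been optimized. A subquadratic bound independent of $M$ remains open.

### Outline

We maintain an explicitly represented dual solution and halve its gap in each phase. There are two solvers.

- Given such a dual solution, sampling finds a much better *primal* solution with about $n^{7/4}$ queries (Section 3).
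- A sum of minors of $f$ on small ground sets can be solved to high accuracy, including its *dual* (Section 4).

A phase uses the first solver to cut $f$ into small minors whose sum has nearly the same minimum as $f$. The second solver then gives the next dual solution. Most of the work goes into keeping the representation from growing between phases.

Sampling differences of greedy vectors by binary search comes from [CLSW, ALS]. Continuous exponential weights is standard; see [HAK]. Lemma 6 is a size-weighted variant of the method of [DJLPY]. Cutting along distance labels in Section 6 is inspired by flow algorithms such as [GR].

## 2. Preliminaries

Assume $f(\emptyset)=0$, which at most doubles $M$. Put $\Lambda=\log_2(4nM)$. The notation $\tilde O$ hides fixed powers of $\Lambda$. All ranges, accuracy parameters and bounds on function values below lie between $2^{-O(\Lambda)}$ and $2^{O(\Lambda)}$. An event is *likely* if it has probability $1-O(\Lambda^{-10})$.

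Let $\varphi$ be submodular on $U$, with $\varphi(\emptyset)=0$. An order $\pi$ of $U$ has the *greedy vector* $\varphi^\pi$, defined by $\varphi^\pi_v=\varphi(X+v)-\varphi(X)$, where $X$ is the set of predecessors of $v$. We identify vectors with modular functions and use these standard facts [F].

- The base polytope $B(\varphi)=\{y:y\le\varphi,\ y(U)=\varphi(U)\}$ is the convex hull of the greedy vectors.
- The Lovász extension is $\hat\varphi(x)=\max_{y\in B(\varphi)}\langle y,x\rangle$. Any order that sorts $x$ decreasingly attains the maximum.
- If $\varphi(U)=0$, then $\hat\varphi(x)=\int_{\mathbb R}\varphi(\{x>\theta\})\,d\theta$.

Write $\operatorname{val}(y)=\min_S y(S)$. For $y\in B(f)$, let $\operatorname{gap}(y)=\min f-\operatorname{val}(y)\ge0$. Both are 1-Lipschitz in $\ell_1$.

A chain $\mathcal C$ of subsets divides $U$ into blocks. Let $\pi^{\mathcal C}$ list these blocks in chain order, each ordered internally by $\pi$.

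**Lemma 2.** Put $d^{\pi,P}=\varphi^{\pi^{\{P\}}}-\varphi^\pi$ and $t=\varphi^{\pi^{\mathcal C}}-\varphi^\pi$.

(a) The vector $d^{\pi,P}$ is nonnegative on $P$ and nonpositive elsewhere. Its $\ell_1$ norm is $2(\varphi-\varphi^\pi)(P)$.

(b) $|t_v|\le\sum_{P\in\mathcal C}|d^{\pi,P}_v|$ for every $v$.

(c) $t(S)\ge0$ whenever $S$ is comparable with every member of $\mathcal C$.

*Proof.* (a) Moving $P$ to the front shrinks the predecessor sets of elements of $P$ and enlarges all others. Also $d^{\pi,P}(P)=(\varphi-\varphi^\pi)(P)$ and $d^{\pi,P}(U)=0$.

(b) Let $v$ lie in the block $P''\setminus P'$ and have predecessor set $X$ in $\pi$. Its new predecessor set lies between $X\cap P''$ and $X\cup P'$. Hence $d_v^{\pi,P'}\le t_v\le d_v^{\pi,P''}$.

(c) Move the members of $\mathcal C$ to the front one at a time. By (a), no move decreases the greedy vector's total on $S$. ∎

We use three facts about log-concave distributions.

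**(F1)** If $X$ is a concave function of a log-concave random vector, then $\Pr[X\ge\mathbb EX]\ge1/e$.

Indeed, $S(s)=\Pr[X\ge s]$ is log-concave by Prékopa's theorem, so $\ln S(\mathbb EX)\ge\mathbb E\ln S(X)\ge-1$.

**(F2)** Let $\ell$ be convex on a convex body in $\mathbb R^d$. Under the density proportional to $e^{-\ell/t}$, we have $\mathbb E\ell\le\min\ell+td$.

To see this, assume $\min\ell=0$. Scaling about a minimizer shows that $s^d\int e^{-s\ell}$ is nondecreasing in $s$. Differentiate at $s=1/t$.

**(F3)** If $X$ is a real log-concave variable and $0\le\mathbb EX\le\alpha$, then $\ln\mathbb Ee^{-X^+}\le-\mathbb EX+O(\alpha^2)$.

Let $\sigma^2=\operatorname{Var}X$. The standard moment comparison [LV] gives $\mathbb E|X-\mathbb EX|\ge c_0\sigma$ for an absolute $c_0>0$. Put $Y=\lambda X^+$, where $\lambda=\min\{1,2\alpha/(c_0\sigma)\}$. Then $\mathbb EY^2=O(\alpha^2)$. Also $\mathbb EY\ge\mathbb EX$: this is clear if $\lambda=1$, and otherwise $\mathbb EY\ge\lambda c_0\sigma/2=\alpha$. Now use $e^{-X^+}\le1-Y+Y^2/2$.

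## 3. From a dual solution to a better primal solution

**Proposition 3.** Let $\varphi$ be submodular on $U$, with $|U|=m$. Suppose we know a distribution $\mu$ on orders and all greedy vectors in its support. Put $g=\varphi-\mathbb E_\mu\varphi^\pi\ge0$.

Let $\mathcal K\subseteq I^U$ be a known compact convex set, where $I$ is an interval of length $\rho$. Let $L\ge0$ be a known affine function on $\mathcal K$. Suppose $\Psi^*:=\min_{\mathcal K}(L+\hat g)\le\Gamma$, and let $0<\epsilon<1/2$.

With $\tilde O(m^{7/4}\epsilon^{-7})$ evaluations of $\varphi$, we likely find $x\in\mathcal K$ such that
$$L(x)+\int\min\Big\{g(\{x>\theta\}),\frac{\Gamma}{\epsilon\rho}\Big\}\,d\theta\le\Psi^*+\epsilon\Gamma. \tag{1}$$

*Proof.* Rescale so that $I=[0,1]$. Replace $\mathcal K$ by $\mathcal K\cap\{L\le\Gamma\}$, which preserves $\Psi^*$. Put $\tau=\Gamma/\epsilon$ and $\Psi=L+\hat g$, and let $\Psi_\tau$ denote the left side of (1). Write $g^\pi=\varphi-\varphi^\pi\ge0$.

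Choose $r=O(\Lambda)$ with $2^{-r}\max g\le\epsilon\Gamma/16$. Set $b=\lceil32r/\epsilon^2\rceil$ and $Q=\lceil m^{1/4}\rceil+1$.

**Step 1: a random convex lower bound.** Fix $x\in\mathcal K$ and write $P_\theta=\{x>\theta\}$. Draw $i$ uniformly from $\{1,\dots,r\}$, and put $H=2^i\tau$ and $w=r2^{-i}$. Thus $\mathbb Ew\le1$ and $wH=r\tau$. Call $\theta$ *light* if $g(P_\theta)\le H$.

Divide $[0,1]$ into $Q$ equal cells and sample $b$ uniform thresholds in each. Let $J_q$ be the interval spanned by the light samples in cell $q$; it may be empty. A further uniform sample can be light and outside $J_q$ only if it is the smallest or largest light sample. So the light thresholds outside $\bigcup_qJ_q$ have expected measure at most $2/b$.

Let $\mathcal C$ consist of the sets $P_\theta$ at the endpoints of the intervals $J_q$. Put $t^\pi=\varphi^{\pi^{\mathcal C}}-\varphi^\pi$ and $t=\mathbb E_\mu t^\pi$. Let $U_q$ be the block between the two endpoint sets of $J_q$. Define
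$$c_q^\pi=\int_{J_q}g^\pi(P_\theta)\,d\theta,\qquad c_q=\mathbb E_\mu c_q^\pi,\qquad \lambda_q=\min\Big\{1,\frac H{Qc_q}\Big\}.$$
Let $u_q^\pi$ be the change in $\varphi^{\pi^{\mathcal C}}$ when $U_q$ is re-sorted by decreasing $x$. If $c_q^\pi=0$, set $u_q^\pi=0$ instead. Define
$$\psi(x')=\langle t,x'\rangle+\sum_q\lambda_q\,\mathbb E_\mu\big[\langle u_q^\pi,x'\rangle^+\big].$$
Re-sorting any collection of blocks gives a greedy vector, and the changes in different blocks add. Hence $\psi\le\hat g$ everywhere.

By Lemma 2(c), $0\le t^\pi(P_\theta)\le g^\pi(P_\theta)$. For $\theta\in J_q$, the set $P_\theta$ is a prefix of the re-sorted order. Therefore
$$\langle u_q^\pi,x\rangle=c_q^\pi-\int_{J_q}t^\pi(P_\theta)\,d\theta\in[0,c_q^\pi]. \tag{2}$$
Since $\langle t,x\rangle=\int t(P_\theta)\,d\theta$, we obtain
$$\psi(x)\ge\sum_q\lambda_qc_q=\sum_q\min\{c_q,H/Q\}\ge\sum_q\int_{J_q}g(P_\theta)\,\mathbf 1[\theta\text{ is light}]\,d\theta.$$
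For $0\le s\le\max g$, we have $\sum_{i=1}^r2^{-i}s\,\mathbf 1[s\le2^i\tau]\ge\min\{s,\tau\}-2^{-r}s$. The light thresholds outside the intervals $J_q$ cost a further $2r\tau/b$ at most. Thus
$$L+\mathbb E[w\psi]\le\Psi\ \text{ on }\mathcal K,\qquad L(x)+\mathbb E[w\psi(x)]\ge\Psi_\tau(x)-\epsilon\Gamma/8. \tag{3}$$

**Step 2: a cheap unbiased sample.** Let $A=2\sum_{P\in\mathcal C}g(P)\le4QH$. Draw $(\pi,P,v)$ with probability $\mu(\pi)|d_v^{\pi,P}|/A$, and put
$$\tilde t=\frac{A\,t_v^\pi}{\sum_{P'\in\mathcal C}|d_v^{\pi,P'}|}\,e_v.$$
If $A=0$, put $\tilde t=0$. By Lemma 2, $\mathbb E\tilde t=t$ and $\|\tilde t\|_1\le A$.

This takes $O(Q+\log m)$ evaluations. The marginal weights $2\mu(\pi)g^\pi(P)$ are known once $\varphi$ is known on $\mathcal C$. Along the order $\pi^{\{P\}}$, the vector $d^{\pi,P}$ changes sign only after $P$. Each of its prefix sums is a value of $g^\pi$ and costs one evaluation. So binary search samples $v$. The coefficient of $e_v$ then costs $O(Q)$ evaluations.

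Define a random convex loss $\ell$ with three mutually exclusive cases.

- With probability $1/2$, let $\ell(x')=2L(x')+2w\langle\tilde t,x'\rangle$.
- With probability $Q^{-2}$, choose $q$ uniformly and draw $\pi$ with probability $\mu(\pi)c_q^\pi/c_q$. Let $\ell(x')=Q^3w\lambda_qc_q\langle u_q^\pi,x'\rangle^+/c_q^\pi$. If $c_q=0$, let $\ell=0$.
- Otherwise let $\ell=0$.

Then $\mathbb E\ell=L+\mathbb E[w\psi]$. The second case needs $O(|U_q|+1)$ evaluations, to find all the numbers $c_q^\pi$ and one vector $u_q^\pi$. The blocks are disjoint, so the expected cost of a loss, including Step 1, is $O(Qb+\log m+m/Q^3)=\tilde O(Q\epsilon^{-2})$.

Suppose $x$ is the centroid of a log-concave distribution $p$ on $\mathcal K$. In the first case, $\ell$ is affine and $|\ell|=O(Qr\tau)$, so Hoeffding's lemma applies. In the second case, (2) shows that $\ell$ is the positive part of a linear function whose $p$-mean lies in $[0,Q^2r\tau]$. So (F3) applies, and this case has probability only $Q^{-2}$. For every $\eta>0$, therefore,
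$$\mathbb E_\ell\ln\mathbb E_pe^{-\eta\ell}\le-\eta\,\mathbb E\ell(x)+O(\eta^2Q^2r^2\tau^2). \tag{4}$$

**Step 3: exponential weights.** Let $p_1$ be uniform on $\mathcal K$ in its affine hull. At step $s$, let $x_s$ be the centroid of $p_s$, generate a loss $\ell_s$ at $x_s$, and set $p_{s+1}\propto p_se^{-\eta\ell_s}$. Take $\eta$ to be a small constant times $\epsilon\Gamma/(Qr\tau)^2$.

After $T$ steps, let $Z=\mathbb E_{p_1}\exp(-\eta\sum_s\ell_s)$. By (3) and (4),
$$\mathbb E\ln Z\le-\eta\sum_s\big(\mathbb E\Psi_\tau(x_s)-\epsilon\Gamma/4\big).$$
Shrink $\mathcal K$ toward a minimizer by a factor $2^{-O(\Lambda)}$, so that $\Psi\le\Psi^*+\epsilon\Gamma/8$ on the smaller body. Jensen's inequality on that body and (3) give
$$\mathbb E\ln Z\ge-O(m\Lambda)-\eta T(\Psi^*+\epsilon\Gamma/8).$$
So for some $T=\tilde O(mQ^2\epsilon^{-4})$, a uniformly chosen iterate satisfies $\mathbb E\Psi_\tau(x_s)\le\Psi^*+\epsilon\Gamma/2$. The run has expected cost $\tilde O(m^{7/4}\epsilon^{-6})$.

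Since $\Psi_\tau\ge0$, Markov's inequality shows that this iterate satisfies (1) with probability at least $\epsilon/4$. Repeat $\tilde O(1/\epsilon)$ times, compute $\Psi_\tau$ at each candidate with $m$ evaluations, and keep the best. Stopping at $\Lambda^{10}$ times the expected cost makes the query bound deterministic. ∎

## 4. Decompositions

A *piece* $j$ consists of a dyadic interval $I_j\subseteq[0,1)$ and disjoint sets $A_j,W_j\subseteq V$. Its *size* is $|W_j|$, and its function is
$$\varphi_j(S)=|I_j|\,\big(f(A_j\cup S)-f(A_j)\big),\qquad S\subseteq W_j.$$
A *decomposition* is obtained from the single piece $([0,1),\emptyset,V)$ by repeating two operations.

- *Halving* replaces a piece by two copies, one on each half of its interval.
- *Cutting* $(I,A,W)$ along a chain $\emptyset=P_0\subset\dots\subset P_r=W$ replaces it by the pieces $(I,A\cup P_{i-1},P_i\setminus P_{i-1})$.

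The pieces whose intervals contain a given point form an ordered partition of $V$. Hence $\sum_j|I_j||W_j|=n$. The *mass* of the decomposition is $m=\sum_j|W_j|$.

A *solution* is a tuple $\mathbf y=(y_j)$ with $y_j\in B(\varphi_j)$. Its sum $y=\sum_jy_j$ lies in $B(f)$, and its gap is $\operatorname{gap}(y)$. The *gap of the decomposition* is the least gap of a solution. Halving preserves it.

A *reference* is a solution given by distributions on orders of the sets $W_j$, with all greedy vectors in their supports known. Its *size* is the number of distinct triples $(j,X,v)$ such that $X$ is the predecessor set of $v$ in a supported order of $W_j$. Two queries per triple determine all these greedy vectors. Solutions other than references appear only in the analysis.

A cut can be undone by *gluing*. For a reference, we concatenate independent orders of the parts. This preserves its size and needs no queries. We compare solutions before and after a cut by gluing the parts back together, and we use the distance $\sum_j\|y_j-y'_j\|_1$.

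**Lemma 4.** Cut each piece $j$ along a chain $\mathcal C_j$. Every solution $\mathbf y$ is within distance
$$2\sum_j\sum_{P\in\mathcal C_j}(\varphi_j-y_j)(P)$$
of a solution of the new decomposition. If $\mathbf y$ is a reference of size $s$, the new solution is a reference of size at most $s$, obtained with $2s$ queries.

*Proof.* Write $y_j$ as an average of greedy vectors, restrict each order to the blocks, and apply Lemma 2. A pair $(X,v)$ becomes $(X\cap W,v)$, where $W$ is the block containing $v$. So the size does not increase. ∎

### Offsets

Given integer *offsets* $\xi_j\in\{0,\dots,a\}^{W_j}$ and a positive integer $R$, define
$$\Phi(z)=\sum_j\hat\varphi_j(z+\xi_j)\quad(z\in[0,R]^V),\qquad \operatorname{cost}(\mathbf y)=\sum_j\big(\hat\varphi_j(\xi_j)-\langle y_j,\xi_j\rangle\big)\ge0.$$
In the $j$th term, $z$ is restricted to $W_j$. The minimax theorem gives
$$\min\Phi=\max_{\mathbf y}\Big\{R\operatorname{val}(y)+\sum_j\langle y_j,\xi_j\rangle\Big\}. \tag{5}$$
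Also $\Phi(z)=\int_0^1\Phi(\lfloor z+\theta\mathbf 1\rfloor)\,d\theta$, because an order that sorts $z+\xi_j$ sorts all its roundings. So with $O(m)$ queries we can round any $z$ to an integer point without increasing $\Phi$. Call an integer point $z$ *$\gamma$-optimal* if $\Phi(z)\le\min\Phi+\gamma$.

**Lemma 5.** Suppose some solution has gap at most $\alpha$ and cost at most $R\delta$. Let $z$ be $\gamma$-optimal. Choose any collection of pieces, and cut each of them into the level sets of $z+\xi_j$, in decreasing order.

Then some solution $\mathbf y^*$ of the old decomposition has gap at most $\alpha+\delta$, has cost at most $R(\alpha+\delta)$, and is within distance $2\gamma$ of a solution of the new decomposition.

*Proof.* A maximizer $\mathbf y^*$ in (5) minimizes $R\operatorname{gap}+\operatorname{cost}$, which gives the first two bounds. Moreover,
$$\sum_j\sum_{\theta\in\mathbb Z}(\varphi_j-y_j^*)(\{z+\xi_j\ge\theta\})=\Phi(z)-\langle y^*,z\rangle-\sum_j\langle y_j^*,\xi_j\rangle\le\gamma.$$
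Apply Lemma 4. ∎

### Solving a decomposition with small pieces

**Lemma 6.** Suppose all pieces have size at most $k$. With $\tilde O(nk+\sum_j|W_j|^2)$ queries we can find either of the following.

(a) A $\gamma$-optimal point for given offsets.

(b) A reference whose gap exceeds that of the decomposition by at most $\gamma$. Its size satisfies the same bound as the number of queries.

*Proof.* Put $d_j=|W_j|$. For each piece we keep a nonempty list of greedy vectors and a polytope $Y_j$, initially $[-3M,3M]^{W_j}$. We maintain $Y_j\supseteq B(\varphi_j)+[-\rho,\rho]^{W_j}$, where $\rho=\min\{1,\gamma/(8m(R+a))\}$.

Let $\ell_j(z)$ and $u_j(z)$ be the maxima of $\langle y,z+\xi_j\rangle$ over the list and over $Y_j$, respectively. Their sums satisfy $\ell\le\Phi\le u$. Suppose $\min u-\min\ell\le E$, where $E\ge\gamma$. We show how to halve this bound.

Put $t=E/(8n)$, $t'=E/(8\sum_jd_j^2)$ and $\eta_j=Ed_j/(8m)$. Let $p\propto e^{-\ell/t}$ on $[0,R]^V$, and let $x$ be its centroid. Let $\bar z$ minimize $\tilde u=\sum_j\tilde u_j$ on the same box, where
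$$\tilde u_j(z)=t'd_j\ln\int_{Y_j}\exp\Big(\frac{\langle y,z+\xi_j\rangle}{t'd_j}\Big)\,dy.$$
The gradient $\bar y_j=\nabla\tilde u_j(\bar z)$ is the centroid of the corresponding density on $Y_j$. By (F2) and the optimality of $\bar z$,
$$u(\bar z)-E/8\le\sum_j\langle\bar y_j,\bar z+\xi_j\rangle\le\sum_j\langle\bar y_j,x+\xi_j\rangle.$$
Also $\mathbb E_p\ell\le\min\ell+E/8$. So if $\langle\bar y_j,x+\xi_j\rangle\le\mathbb E_p\ell_j+2\eta_j$ for all $j$, then $\min u-\min\ell\le E/2$ and we are done.

Otherwise choose a violating $j$, and compute its greedy vector at $x+\xi_j$ with $O(d_j)$ queries. One of two cases holds.

*Case 1: $\hat\varphi_j(x+\xi_j)\le\langle\bar y_j,x+\xi_j\rangle-\eta_j$.* Intersect $Y_j$ with $\{y:\langle y-\bar y_j,x+\xi_j\rangle\le0\}$. This preserves the required inclusion. By (F1), $\min\tilde u$ falls by $\Omega(t'd_j)$.

*Case 2: $\hat\varphi_j(x+\xi_j)\ge\mathbb E_p\ell_j+\eta_j$.* Add the greedy vector to the list. Its affine function minus the old $\ell_j$ is concave and has $p$-mean at least $\eta_j$. By (F1), $-t\ln\int e^{-\ell/t}$ rises by $\Omega(\min\{t,\eta_j\})=\Omega(Ed_j/(nk+m))$.

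We then recompute $p$ and $\bar z$ and repeat. Restricting the integrals to copies of their domains shrunk toward an optimum shows that the two potentials are within $O(E\Lambda)$ of $\min u$ and $\min\ell$, respectively. Both therefore stay within $O(E\Lambda)$ of $\min\Phi$. Each is monotone, so halving $E$ costs $O(\Lambda(nk+\sum_jd_j^2))$ queries.

After $O(\Lambda)$ halvings, $\min u-\min\ell\le\gamma$. Rounding a minimizer of $u$ gives (a). For (b), use zero offsets and $R=1$. By minimax, some convex combinations of the listed vectors have a sum $y$ with $\operatorname{val}(y)=\min\ell\ge\min\Phi-\gamma$. ∎

### Solving a decomposition with a reference

**Lemma 7.** Suppose there are $J$ pieces and we have a reference $\mathbf y^0$ with cost zero and gap at most $D$. For $\gamma<RD/2$, we likely find a $\gamma$-optimal point with
$$\tilde O\big(J(R+a)\,(m(R+a))^{7/4}\,(RD/\gamma)^7\big)$$
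queries.

*Proof.* Put $g_j=\varphi_j-y_j^0$. Up to an additive constant, $\Phi$ equals
$$\Psi(z)=\big[\langle y^0,z\rangle-R\operatorname{val}(y^0)\big]+\sum_j\hat g_j(z+\xi_j).$$
Both terms are nonnegative. By (5) and the zero cost of $\mathbf y^0$, we have $\min\Psi\le RD$.

Take the direct sum of $R+a$ copies of every $\varphi_j$, indexed by $s=1,\dots,R+a$. One evaluation costs $O(J(R+a))$ queries. Let $\mathcal K$ consist of the vectors $x_{j,s,v}=\zeta_{v,s-\xi_{j,v}}$, where $\zeta_{v,i}$ is nonincreasing in $i$, equals 1 for $i\le0$, and equals 0 for $i>R$. Put
$$L(x)=\sum_vy_v^0\sum_{i=1}^R\zeta_{v,i}-R\operatorname{val}(y^0).$$
The $0/1$ points of $\mathcal K$ correspond to integer points $z$, and $L+\hat g$ equals $\Psi(z)$ at them. Thresholding any point of $\mathcal K$ at $\theta\in[0,1)$ gives such a $0/1$ point.

Apply Proposition 3 with $\Gamma=RD$ and $\epsilon=\gamma/\Gamma$. Some threshold of its output satisfies $L+\min\{g,\Gamma/\epsilon\}\le\min\Psi+\gamma<\Gamma/\epsilon$. The truncation is inactive there, so the corresponding $z$ is $\gamma$-optimal. We find it by evaluating all threshold sets. ∎

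### Random offsets create few large level sets

**Lemma 8.** Consider pieces of total size at most $m$, each partitioned into groups. Let the offsets be constant on each group, independent between groups, and each uniform on a set of $\beta\ge m/k$ integers. Then
$$\mathbb E\max_{z\in\{0,\dots,R\}^V}\sum_W(|W|-1)\min\{|W|,k\}\le2\sum_{\text{groups }H}|H|(|H|-1)+4nk\,(1+\ln(R+1)),$$
where $W$ ranges over the nonempty level sets of all the vectors $z+\xi_j$.

*Proof.* Sample $S\subseteq V$ by including each element independently with probability $1/k$. For a set $W$ of size $s$, put $\phi(s)=\mathbb E(|S\cap W|-1)^+$. Then $\phi(s)=\frac1k\sum_{i=0}^{s-1}(1-(1-1/k)^i)$, so
$$\frac{(s-1)\min\{s,k\}}{4k^2}\le\phi(s)\le\frac{s(s-1)}{2k^2}.$$

Fix $S$, and choose one sampled representative from each group that meets $S$. Let $Y_z$ count the representatives whose value of $z+\xi_j$ equals that of an earlier representative in the same piece. Then
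$$\sum_W(|S\cap W|-1)^+\le\sum_H(|S\cap H|-1)^++Y_z.$$
Put $n_j=|S\cap W_j|$. Revealing the offsets one at a time gives $\mathbb Ee^{Y_z}\le\exp(\sum_jn_j(n_j-1)/\beta)$. Since $Y_z$ depends only on $z|_S$,
$$\mathbb E\max_zY_z\le|S|\ln(R+1)+\sum_jn_j(n_j-1)/\beta.$$
The average of the right side over $S$ is at most $(n/k)(\ln(R+1)+1)$. Finish by using $\max_z\mathbb E_S\le\mathbb E_S\max_z$. ∎

## 5. The phase invariant

Let $h=\lfloor n^{1/30000}\rfloor$. Add fewer than $h^4$ dummy elements so that $h^4$ divides $n$. Put $k_i=n/h^i$. Our query budget is $\tilde O(nk_1)$.

If $h\le\Lambda^{C_0}$ for a suitable large constant $C_0$, then Lemma 6 applied to $f$ itself already meets this budget. So assume $h>\Lambda^{C_0}$. Then $n$ is large, and $h$ exceeds each of the fixed polylogarithmic factors below.

The intervals that have ever been halved are the internal nodes of a binary tree. Its *leaves* partition $[0,1)$. We show in Section 7 that there are always at most $h^3$ leaves. The pieces containing a given element have disjoint intervals, so the mass is always at most $h^3n$.

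**Invariant for $\Delta$.** We have a decomposition and a reference with these properties.

1. Every piece has a leaf interval and size at most $k_2$.
2. $\sum_j(|W_j|-1)\le hn$.
3. The reference has size $\tilde O(nk_1)$ and gap at most $\Delta$.

Cutting $V$ into singletons gives the invariant for $\Delta=2nM$.

**Proposition 9.** Given the invariant for $\Delta>1/4$, we likely obtain it for $\Delta/2$ with $\tilde O(nk_1)$ queries. The tree gains $\tilde O(h^2)$ leaves, and its depth grows by $O(\Lambda^2)$.

The proof occupies the rest of this section and the next two. Put $\delta=\Delta/\Lambda^5$ and $G=h^4$.

Give every element of a piece $(I,A,W)$ the *label* $\lceil|A\cup W|/k_4\rceil\in\{1,\dots,G\}$. Then glue the pieces over each leaf $I$ into one piece $(I,\emptyset,V)$. All orders of the reference are sorted by increasing label. Labels are inherited under halving and cutting.

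A *group* is the set of elements of one piece that share a label. Each initial group consists of one former piece and fewer than $k_4$ further elements. Hence
$$|H|\le2k_2\ \text{ for every group},\qquad \sum_H|H|^2\le2k_2hn+2h^3Gk_4^2=4nk_1. \tag{6}$$

## 6. Bringing a good solution close to the reference

In this section a piece is *active* if its size exceeds $k_4$. Relative to the current reference $\mathbf y^0$, define the *length* of a solution by
$$\operatorname{len}(\mathbf y)=\sum_{j\text{ active}}\|y_j-y_j^0\|_1.$$

**Lemma 10.** Using only cuts and $\tilde O(nk_1)$ queries, we likely reach a decomposition with $O(h^{11})$ pieces that has a solution with gap at most $112\delta$ and length $\tilde O(h^{224}\Delta)$. The orders of the reference remain sorted by label.

*Proof.* **A primal–dual pair.** Suppose the reference has gap at most $D$, where $D\ge\Delta$, and let $R\ge1$. Let $\mathcal K_R$ consist of the pairs $(z,(x_j))$ such that

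- $z\in[0,R]^V$;
- $\|x_j-z|_{W_j}\|_\infty\le1$ for active $j$;
- $x_j=z|_{W_j}$ for inactive $j$.

Put $g_j=\varphi_j-y_j^0$ and
$$\Psi_R(z,x)=\langle y^0,z\rangle-R\operatorname{val}(y^0)+\sum_j\hat g_j(x_j).$$
Let $\mathbf y^*$ minimize $R\operatorname{gap}+\operatorname{len}$. By minimax,
$$\min_{\mathcal K_R}\Psi_R=R(\operatorname{val}(y^*)-\operatorname{val}(y^0))-\operatorname{len}(\mathbf y^*)\le RD.$$

Write $b_j=y_j^*-y_j^0$. For $R'\le R$ and $(z,x)\in\mathcal K_{R'}$, put $Z_\theta=\{z>\theta\}$ and
$$g(\theta)=\sum_jg_j(\{x_j>\theta\}),\qquad \sigma(\theta)=\sum_j(\varphi_j-y_j^*)(\{x_j>\theta\}).$$
Expanding the definitions gives
$$\Psi_{R'}(z,x)=R'(\operatorname{val}(y^*)-\operatorname{val}(y^0))-\operatorname{len}(\mathbf y^*)+E_1+E_2+E_3, \tag{7}$$
where
$$E_1=\int_0^{R'}\!\big(y^*(Z_\theta)-\operatorname{val}(y^*)\big)d\theta,\quad E_2=\sum_{j\text{ active}}\sum_v\big(|b_{j,v}|-b_{j,v}(z_v-x_{j,v})\big),\quad E_3=\int\sigma(\theta)\,d\theta.$$
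Every integrand and summand here is nonnegative.

**The initial length.** Initially every $W_j$ equals $V$, and $\sum_j\varphi_j=f$. Take $R=2n+1$ and an exact minimizer of $\Psi_R$, so that $E_1=E_2=E_3=0$.

The thresholds in $(0,R)$ at distance more than 1 from every $z_v$ have positive measure. At such a threshold, $\{x_j>\theta\}=Z_\theta$ for all $j$. For almost all of them, $f(Z_\theta)=y^*(Z_\theta)=\operatorname{val}(y^*)$. So $\mathbf y^*$ has gap zero. Comparing it with $\mathbf y^0$ gives $\operatorname{len}(\mathbf y^*)\le(2n+1)\Delta$.

**Finding potentials.** Now suppose some solution has gap at most $\alpha$ and length at most $C$. Set $R=C/\delta$, so that $\operatorname{gap}(y^*)\le\alpha+\delta$. Given a scale $s\in[2,R]$, put
$$\gamma=\frac{s\delta}{4G\Lambda^{10}},\qquad \epsilon=\frac{\gamma}{7RD}.$$
Apply Proposition 3 with $\Gamma=RD$ and $\rho=R+2$ to the direct sum of the pieces. An extra zero function on $V$ carries the coordinates $z$.

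For the output, compute $\mathcal B=\{\theta:g(\theta)>\Gamma/(\epsilon\rho)\}$ with $O(m)$ queries. By (1), its measure is at most $2\epsilon\rho\le6\epsilon R$. Apply the map $\chi(u)=\int_0^u\mathbf 1[\theta\notin\mathcal B]\,d\theta$ to every coordinate.

This map is nondecreasing and 1-Lipschitz, so the new point $(z,x)$ lies in $\mathcal K_{R'}$, where $R'=\chi(R)\ge R-6\epsilon R$. It deletes the thresholds in $\mathcal B$ from the level-set integrals, whose integrands $g(\theta)$ and $y^0(Z_\theta)-\operatorname{val}(y^0)$ are nonnegative. Hence $\Psi_{R'}(z,x)\le\min\Psi_R+\epsilon RD$. By (7),
$$E_1+E_2+E_3\le\epsilon RD+(R-R')D\le\gamma.$$

**A local estimate.** We claim that for every interval $J$,
$$\int_Jg(\theta)\,d\theta+\sum_{j\text{ active}}\ \sum_{v:\ z_v,\,x_{j,v}\in J}|b_{j,v}|\le|J|D+\gamma. \tag{8}$$
On the one hand, $\int_J(y^*-y^0)(Z_\theta)\,d\theta\le|J|D+E_1$. Here we use that the integrand vanishes outside $[0,R']$. On the other hand,
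$$\int_J\sum_jb_j(\{x_j>\theta\})\,d\theta\ge\int_Jg(\theta)\,d\theta-E_3.$$
The first integral minus the second equals $\sum_{j\text{ active}}\sum_v\lambda_{j,v}b_{j,v}(z_v-x_{j,v})$. Here $\lambda_{j,v}\in[0,1]$ is the fraction of the segment between $z_v$ and $x_{j,v}$ that lies in $J$, taken to be 1 when both ends lie in $J$. This sum is at least $\sum\lambda_{j,v}|b_{j,v}|-E_2$, which proves (8).

**The cuts.** Let $\zeta_i$ be the $(ik_4)$th smallest coordinate of $z$, for $i=1,\dots,G$. An interval containing no $\zeta_i$ contains fewer than $k_4$ coordinates of $z$. Draw $u$ uniformly from $[s,2s]$. Cut every active piece along the sets $\{x_j>\theta\}$, for the $2G$ thresholds $\theta=\zeta_i\pm u$.

The expected sum of $\sigma$ over these thresholds is at most $2G\gamma/s$. By (8), the expected sum of $g$ is $O(GD)$. By Markov's inequality and Lemma 4, it is likely that the cuts move $\mathbf y^*$ by at most $\delta$ and move the reference by $\tilde O(GD)$.

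Each new piece corresponds to an interval between consecutive thresholds. If that interval lies in none of the sets $(\zeta_i-u,\zeta_i+u]$, then its 1-neighborhood contains no $\zeta_i$, and the piece is inactive. So every element of a new active piece has $z_v,x_{j,v}\in[\zeta_i-3s,\zeta_i+3s]$ for some $i$.

Apply (8) to these $G$ intervals, and add the movement of the two solutions. The parameters change as follows:
$$\alpha\to\alpha+2\delta,\qquad D\to\tilde O(GD),\qquad C\to\tilde O(sGD).$$

**Iteration and cost.** Perform this step 56 times, with $s_i=2n^{1-i/56}$. After step $i$ we may take $D=\tilde O(G^i\Delta)$ and $C=\tilde O(s_iG^i\Delta)$. At $i=56$ these are the claimed bounds.

There are at most $h^3n/k_4=h^7$ active pieces, so there are $O(h^{11})$ pieces in all. At step $i$, we have $\epsilon^{-1}=\tilde O(n^{1/56}G^{2i-1})$. Proposition 3 therefore costs
$$\tilde O\big(h^{11}(h^3n)^{7/4}(n^{1/56}h^{448})^7\big)=\tilde O(n^{15/8}h^{3153})=\tilde O(n^{1.99}).$$
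Updating the reference costs $\tilde O(nk_1)$ by Lemma 4. Its new orders are restrictions of the old ones, so they remain sorted by label. ∎

## 7. Completing the phase

### 7.1 Eliminating large pieces

Let $S_{j,t}$ be the set of elements of piece $j$ with label at most $t$. Define the *crossing* of $y_j$ by
$$\kappa_j(y_j)=\sum_{t=1}^{G-1}(\varphi_j-y_j)(S_{j,t}).$$
By Lemma 4, cutting a piece into its groups moves $y_j$ by at most twice its crossing.

**Lemma 11.** With $\tilde O(nk_1)$ further queries, we likely reach a decomposition with gap $O(\Lambda\delta)$, all sizes at most $k_1$, and $\sum_j|W_j|^2=\tilde O(nk_1)$. The tree gains $\tilde O(h)$ leaves, and its depth grows by $O(\Lambda^2)$.

*Proof.* We work in rounds. In round 0, the active pieces are those of size greater than $k_4$. In later rounds, they are those of size greater than $k_1$.

We maintain a number $X$ such that some solution has total crossing at most $X$ on the active pieces. The gap of this solution starts at $112\delta$ or less and grows by at most $3\delta$ per round. There will be $O(\Lambda)$ rounds, so it stays below $\Delta$.

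The reference from Lemma 10 has zero crossing, so $\kappa_j(y_j)\le G\|y_j-y_j^0\|_1$. Thus we may start with a bound $X=\tilde O(h^{228}\Delta)$ that is at least $\Delta$. The initially inactive pieces have squared sizes summing to at most $h^3nk_4=nk_1$.

While $X>\delta$, perform the following four steps.

**(i) Replicate.** Let $K_0$ be the least power of two that is at least $48\Lambda^5$. Choose $r=O(\Lambda)$ with $2^{-r}\cdot4MGn\le\delta/4$.

By repeated halving, divide the interval of each active piece into parts of relative lengths $1/2,1/4,\dots,2^{-r},2^{-r}$. Divide each part into $K_0$ equal intervals. This produces $K=K_0(r+1)$ *replicas* of the piece. Their relative weights $\omega_1\ge\dots\ge\omega_K$ satisfy
$$\omega_i\le K_0^{-1}\sum_{i'\ge i}\omega_{i'}+2^{-r}. \tag{9}$$
Dividing a solution proportionally preserves its gap and total crossing. In round 0 we skip this step and take $K=1$.

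**(ii) Compute a reference.** Temporarily cut all replicas into their groups. The resulting decomposition has gap at most $\Delta+2X$. Apply Lemma 6(b) and glue the groups back. This gives a reference with gap at most $D=2\Delta+2X$, whose orders on the replicas are sorted by label.

**(iii) Choose offsets.** Let $\beta=h^4$. In the $i$th replica of a piece, give label $t$ the offset
$$2(2K-i)\beta(G-t)+U,$$
where $U$ is uniform on $\{0,\dots,\beta-1\}$, independently for each replica and label. Inactive pieces get zero offsets.

The offset drops by between $K\beta$ and $4K\beta$ from each label to the next. So the cost of any solution is between $K\beta$ and $4K\beta$ times its crossing on the replicas. In particular, the reference has cost zero.

**(iv) Cut.** Put $R=\lceil4K\beta X/\delta\rceil$ and $\gamma=\delta/G$. Find a $\gamma$-optimal $z$ by Lemma 7. Cut each replica into the level sets of $z+\xi_j$, in decreasing order.

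**The crossing decreases.** Lemma 5 gives a solution $\mathbf y'$ of the new decomposition, with the gap bound increased by at most $3\delta$. Its crossing, measured in the uncut replicas, is at most
$$\frac{2R\Delta}{K\beta}+2G\gamma\le12\Lambda^5X. \tag{10}$$
We now bound its crossing in the new pieces.

Fix a piece that was replicated, with function $\varphi$, label sets $S_t$ and crossing function $\kappa$. Write the part of $\mathbf y'$ on replica $i$ as $\omega_iu_i$. Then $u_i$ is an average of greedy vectors of $\varphi$ whose orders sort $z+\xi_i$ decreasingly. Put $\kappa_i=\kappa(u_i)$ and $\kappa_0=0$.

Let $\pi_i$ sort $z+\xi_i$ decreasingly, breaking ties by increasing label. Within each new piece, every $S_t$ is a prefix of this order. So the total crossing of the new pieces from replica $i$ is exactly
$$\omega_i\big(\kappa_i-\kappa(\varphi^{\pi_i})\big)\ge0.$$

We claim that $\kappa(\varphi^{\pi_i})\ge\kappa_{i-1}$. This is clear for $i=1$. For $i\ge2$, let $\pi$ be any order that sorts $z+\xi_{i-1}$ decreasingly. If $v$ has a larger label than $v'$, then
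$$(\xi_{i,v}-\xi_{i,v'})-(\xi_{i-1,v}-\xi_{i-1,v'})\ge2\beta-2(\beta-1)>0.$$
So if $v$ precedes $v'$ in $\pi$, it also precedes $v'$ in $\pi_i$.

Transform $\pi$ into $\pi_i$ by adjacent swaps of pairs on which the two orders disagree. Each swap moves an element ahead of one whose label is no larger. By submodularity, it transfers a nonnegative amount of the greedy vector to the element moving ahead. No total on a set $S_t$ increases, so $\kappa$ does not decrease. Since $\kappa$ is affine, averaging over $\pi$ proves the claim.

It follows that $\kappa_i$ is nondecreasing in $i$. By (9), the new crossing from all replicas of this piece is at most
$$\sum_i\omega_i(\kappa_i-\kappa_{i-1})\le K_0^{-1}\sum_i\omega_i\kappa_i+2^{-r}\kappa_K.$$
Sum over the replicated pieces, using (10) and $\kappa_K\le4MG|I_j||W_j|$. In every round after round 0, the total is at most $X/4+\delta/4$, so we can halve $X$. In round 0, the new crossing is at most the bound (10), and we replace $X$ by $12\Lambda^5X$.

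After $O(\Lambda)$ rounds, $X\le\delta$. We then cut the remaining active pieces into groups, which increases the gap bound by at most $2\delta$.

**Sizes.** Suppose the groups in the replicas satisfy $\sum_H|H|^2\le4nk_1$. This holds in round 0 by (6). Apply Lemma 8 with $k=k_1$; it applies because $\beta\ge m/k_1$. It is likely that the new pieces satisfy
$$\sum_W(|W|-1)\min\{|W|,k_1\}=\tilde O(nk_1).$$
So the new inactive pieces have squared sizes summing to $\tilde O(nk_1)$. The new active pieces have total size $\tilde O(n)$, and there are $\tilde O(h)$ of them.

After the next replication, their groups satisfy $\sum_H|H|^2=\tilde O(Knk_2)\le4nk_1$. So the supposition holds in every round. This proves the size bounds. Each round adds $\tilde O(h)$ leaves and $O(\Lambda)$ depth to the tree.

**Queries.** By the size bounds, step (ii) costs $\tilde O(nk_1)$. In step (iv), $R+a=\tilde O(h^{232})$ and $RD/\gamma=\tilde O(h^{464})$. Each round cuts at most $h^7$ pieces into at most $R+a+1$ parts each, so there are $\tilde O(h^{239})$ pieces. Lemma 7 costs
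$$\tilde O\big(h^{471}(nh^{235})^{7/4}h^{3248}\big)=\tilde O(n^{7/4}h^{4131})=\tilde O(n^{1.9}).\qquad∎$$

### 7.2 Restoring the invariant

We use the following operation, called *pruning*. Give every element of every piece an independent offset, uniform on $\{0,\dots,\beta-1\}$ with $\beta=h^3n$. Every solution then has cost at most $4\beta Mn$. Take $R=\lceil4\beta Mn/\delta\rceil$, find a $\delta$-optimal point $z$ by Lemma 6(a), and cut all pieces into the level sets of $z+\xi_j$.

By Lemma 5, pruning increases the gap of the decomposition by at most $3\delta$. By Lemma 8 with $k=1$ and singleton groups, it is likely that afterwards
$$\sum_j(|W_j|-1)=\tilde O(n). \tag{11}$$

Starting from the output of Lemma 11, do the following.

1. Prune once.
2. Repeat $r'=O(\Lambda)$ times: halve every piece of size greater than $k_2$, then prune. Choose $r'$ so that $4Mh^3n2^{-r'}\le\delta$.
3. Cut every remaining piece of size greater than $k_2$ into singletons.
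4. While some piece has an interval that is not a leaf, halve all such pieces, then prune.
5. Compute a reference by Lemma 6(b), with accuracy $\delta$.

The first pruning costs $\tilde O(nk_1)$ by Lemma 11. At every later call to Lemma 6, each piece has been halved at most once since (11) last held. So
$$\sum_j|W_j|^2\le m+k_1\sum_j(|W_j|-1)=\tilde O(nk_1),$$
and every call is within budget.

By (11), each repetition in step 2 halves $\tilde O(n/k_2)=\tilde O(h^2)$ pieces. A piece cut in step 3 descends from pieces that were halved in every repetition, so its interval has length at most $2^{-r'}$. Replacing the solution on all such pieces by greedy vectors moves it by at most $\delta$. Step 4 does not change the tree. This proves the bounds on the tree in Proposition 9.

There are $O(\Lambda)$ phases. By induction over the whole run, the tree therefore always has $\tilde O(h^2)\le h^3$ leaves and depth $O(\Lambda^3)$.

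In particular, step 4 has $O(\Lambda^3)$ repetitions. The final reference has gap $O(\Lambda^3\delta)\le\Delta/2$ and size $\tilde O(nk_1)$. Every piece has a leaf interval and size at most $k_2$, and (11) gives property 2 of the invariant. This proves Proposition 9. ∎

### 7.3 Proof of Theorem 1

Run $O(\Lambda)$ phases, until $\Delta\le1/4$. Gluing over each leaf and mixing the leaves gives a distribution on orders of $V$ with known greedy vectors. Their mean $y$ has gap at most $1/4$.

Apply Proposition 3 to $f$ with $\mathcal K=[0,1]^V$, $L(x)=\langle y,x\rangle-\operatorname{val}(y)$ and $\Gamma=\epsilon=1/4$. Some threshold set $S$ of its output satisfies
$$y(S)-\operatorname{val}(y)+\min\{f(S)-y(S),1\}\le5/16.$$
Hence $f(S)<\operatorname{val}(y)+1\le\min f+1$. We find $S$ with $n+1$ further queries.

The run depends on $O(\Lambda^4)$ likely events. So with probability at least $1/2$ it succeeds within $\tilde O(nk_1)=\tilde O(n^{2-c})$ queries.

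Whatever the random choices, $y$ lies in $B(f)$. The inequality $f(S)<\operatorname{val}(y)+1$ therefore certifies the answer. We restart if a step cannot be carried out, the query budget is exceeded, or this final check fails. The resulting algorithm is always correct and has the stated expected number of queries. ∎

## 8. Short certificates

**Proposition 12.** For every real-valued submodular $f$ there are $O(n\log n)$ sets such that every submodular function agreeing with $f$ on them has the same minimum value as $f$.

*Proof.* We use two known facts. First, every point of a $d$-dimensional polytope is the midpoint of two points lying in faces of dimensions $\lfloor d/2\rfloor$ and $\lceil d/2\rceil$; see [B+] and its generalization [D]. Second, a face of a base polytope is the product of the base polytopes of the minors along some chain, whose blocks $W$ satisfy $\sum_W(|W|-1)=\dim(\text{face})$ [F].

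Let $C(d)$ be the number of values needed in the worst case to exhibit a base on $d+1$ elements as an average of greedy vectors. Then $C(1)\le4$. For $d\ge2$, write the base as a midpoint as above. Record the values on the two chains and recurse on their non-singleton blocks. This gives
$$C(d)\le O(d)+\sum_iC(d_i),\qquad \sum_id_i\le d,\quad d_i\le\lceil d/2\rceil.$$
Hence $C(d)=O(d\log d)$.

By Edmonds' min–max theorem, some $y\in B(f)$ has $\operatorname{val}(y)=\min f$. The values recorded for $y$ certify the lower bound, and one minimizer certifies the upper bound. ∎
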